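\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\CT}{{\mathcal T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Incompressible States of Attractive Hubbard Models]{The Incompressible Ground States of Attractive Hubbard Models}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Hubbard model, charge gap, fractional topological insulator, gap labelling, Lee--Yang zeros}

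\begin{abstract}
We study spin-$1/2$ fermions on a periodic lattice of any dimension, with time-reversal invariant hopping of finite range and an on-site attraction of any strength. We prove that the density, as a function of the chemical potential, can have a plateau only at an even number of particles per unit cell. On a plateau, the ground state on large tori is unique, uniformly gapped, and joined to a product state by a gapped path. In particular, these models have neither spontaneously charge-ordered insulators nor fractional topological insulators. At all other chemical potentials, pair correlations cannot decay faster than a fixed power. For the Hofstadter--Hubbard model with arbitrary real flux, every plateau obeys the Diophantine equation of the non-interacting theory.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the insulating ground states of lattice fermions that attract each other on site. The hopping is periodic, of finite range, and invariant under time reversal. It may be frustrated, it may contain spin-orbit coupling, and its bands may be flat or topologically non-trivial.

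A system is incompressible where its density, as a function of the chemical potential, has a plateau. Without interaction the plateaus are the band gaps, and they carry an even number of particles per unit cell. In general, interactions can create further plateaus, at which the ground state breaks translation symmetry or is a fractional topological insulator \cite{LS09}. Can an on-site attraction do this?

The accepted picture is that it cannot, and that a partially filled band turns into a compressible superfluid; see \cite{MRR}, and \cite{WHT} for simulations with topological bands. Apart from exactly solvable cases such as the chain \cite{LW}, we know of no proof, even for nearest neighbor hopping on $\Z^2$. Theorems of Lieb--Schultz--Mattis type do not decide the question, because symmetry breaking and topological order are exactly the alternatives they leave open.

We show that the answer is no, in every dimension and at every coupling strength. More precisely, the thermodynamic condition of incompressibility already forces a unique gapped ground state, and with it the filling rules of band theory.

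\bigskip

We now describe the model. Let $\Gamma=\Z^d\times\{1,\dots,p\}$, so that a unit cell has $p$ sites, and let $|x-y|$ be the $\ell^\infty$ distance between the cells of $x$ and $y$. With the annihilation operators $c_x=(c_{x\uparrow},c_{x\downarrow})^T$ we form
$$
n_x=c_x^*c_x,\quad b_x=c_{x\downarrow}c_{x\uparrow},\quad \phi_x=b_x+b_x^*,\quad N=\sum_x n_x,\quad B=\sum_x\phi_x .
$$
The hopping is given by $2\times2$ matrices $K_{xy}$, $x\ne y$, with
\begin{equation}\label{e.tr}
K_{yx}=K_{xy}^*,\qquad \sigma_2\overline{K_{xy}}\sigma_2=K_{xy},
\end{equation}
where $\sigma_j$ denotes a Pauli matrix. The Hamiltonian is
\begin{equation}\label{e.ham}
H=\sum_{x\ne y}c_x^*K_{xy}c_y+\sum_x\big(v_xn_x-U_xb_x^*b_x\big),\qquad v_x\in\R,\quad U_x\ge0 .
\end{equation}
We assume that $K,v,U$ are $\Z^d$-periodic and that $K_{xy}=0$ for $|x-y|>r$.

Let $\CT_L$ be the family of tori $\Lambda$ obtained from $\Gamma$ by imposing periods $L_1,\dots,L_d\in[L,2L]$, and put $|\Lambda|=L_1\cdots L_d$. Denote by $E_\Lambda(\mu)$ the lowest eigenvalue of $H_\Lambda-\mu N$ on Fock space, and by $\omega_\Lambda$ the normalized trace over its eigenspace. Cutting the tori into large cubes shows that
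$$
e(\mu)=\lim_{L\to\infty}E_\Lambda(\mu)/|\Lambda|
$$
exists. It is a concave function. The \emph{gap} of a Hermitian matrix will mean the difference of its two lowest eigenvalues, counted with multiplicity.

\begin{definition}
A \emph{plateau} is an open interval on which $e$ is affine, and its \emph{density} is $\rho=-e'$. A \emph{pair correlation function} at $\mu$ is a pointwise limit $G$, along a sequence of tori with $L\to\infty$, of the functions
$$
G_\Lambda(x,y,\tau)=\omega_\Lambda\big(\phi_x\,e^{-\tau(H_\Lambda-\mu N-E_\Lambda(\mu))}\,\phi_y\big),\qquad \tau\ge0 .
$$
\end{definition}

\begin{theorem}\label{t.main}
For $\mu\in\R$, the following are equivalent.
\begin{itemize}
\item[(a)] $\mu$ belongs to a plateau.
\item[(b)] Some pair correlation function at $\mu$ satisfies
\begin{equation}\label{e.moment}
\sup_x\sum_y\int_0^\infty(1+|x-y|+\tau)^{4d(d+1)}\,|G(x,y,\tau)|\,d\tau<\infty .
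\end{equation}
\item[(c)] There is $g>0$ such that the gap of $H_\Lambda-\mu N$ is at least $g$ for all large $L$ and all $\Lambda\in\CT_L$.
\end{itemize}
If they hold, then the density of the plateau is an even integer, and $g$ can be chosen so that, on these tori, the gap of $H_\Lambda-\mu N-hB$ is at least $\sqrt{g^2+h^2}$ for every $h\in\R$.
\end{theorem}

For the standard models this has the following consequences.

\begin{coro}\label{c.main}
{\rm (a)} If $p=1$, there is no plateau with $0<\rho<2$. Thus the attractive Hubbard model on $\Z^d$ has no charge gap at any such density.

{\rm (b)} Let $t_{xy}$ be a periodic Hermitian scalar hopping of finite range whose bonds form a bipartite graph on $\Gamma$. For the half-filled repulsive model
$$
\sum_{x\ne y}t_{xy}c_x^*c_y+\sum_xU_x(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)-\eta(N_\uparrow-N_\downarrow),
$$
the value of $N_\uparrow-N_\downarrow$ per cell on any plateau in the field $\eta$ belongs to $p+2\Z$. For nearest neighbor hopping on $\Z^d$, the only magnetization plateaus are the saturated ones.
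\end{coro}

\begin{proof}
Part (a) is contained in Theorem~\ref{t.main}. For (b), substitute $\pm c_{x\downarrow}^*$ for $c_{x\downarrow}$, with opposite signs on the two sublattices. Up to a constant, this gives $H-\eta N$ with $K_{xy}=\mathrm{diag}(t_{xy},\overline{t_{xy}})$ and $v_x=U_x/2$. It turns $N_\uparrow-N_\downarrow$ into $N-p|\Lambda|$.
\end{proof}

Our second result concerns the time-reversal invariant Hofstadter--Hubbard model \cite{CO,WHT}. Here $\Gamma=\Z^2$, $v_x=0$, $U_x=U\ge0$, and
\begin{equation}\label{e.hof}
K_{xy}=-e^{2\pi iA_{xy}\sigma_3}\quad\text{for nearest neighbors }x,y,
\end{equation}
where $A_{xy}=-A_{yx}$ has circulation $\alpha\in\R$ around every plaquette. The energy density $e(\alpha,\mu)$ is a uniform limit of energies per site of squares, and is therefore continuous.

\begin{theorem}\label{t.flux}
Suppose that $\mu_0$ belongs to a plateau at flux $\alpha_0$. Then there are open intervals $I\ni\mu_0$, $J\ni\alpha_0$ and integers $k_0,k_1$ such that, for each $\alpha\in J$, the interval $I$ is a plateau with density
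\begin{equation}\label{e.dioph}
\rho(\alpha)=2(k_0+k_1\alpha).
\end{equation}
\end{theorem}

\begin{remark}
By (c) and \cite{HK}, the ground state on a plateau is translation invariant and clusters exponentially, so it has no charge order beyond the period of the Hamiltonian. It has no topological order either. Indeed, raise $h$ from $0$ to $1$, and then scale $H-\mu N$ down to zero. By Theorem~\ref{t.main} and Proposition~\ref{p.key}(a) below, the gap stays at least $\min(g,1)$, and the path ends at $-B$, whose ground state is a product state. The path does not conserve $N$, which is why ordinary topological insulators are not excluded.
\end{remark}

\begin{remark}
Lieb \cite{L89} proved uniqueness of the ground state at fixed even $N$ for real connected hopping, without a bound on the gap. The Lieb--Schultz--Mattis theorem and its extensions \cite{LSM,O,H04,NS,BBDF} derive integer filling from the \emph{assumption} of a unique gapped ground state. The corresponding argument for even filling in the presence of spin-orbit coupling is in \cite{WPVZ}. Tasaki and Watanabe \cite{TW} exclude a charge gap under the assumption of off-diagonal long-range order. The main new implication in Theorem~\ref{t.main} is from (a) to (c), which makes such assumptions unnecessary. We do not prove long-range order away from the plateaus, only the failure of \eqref{e.moment}.
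\end{remark}

\begin{remark}
For $U=0$, \eqref{e.dioph} is the gap labelling of the Hofstadter butterfly \cite{TKNN,DAZ}. By St\v{r}eda's formula \cite{S82} the slope $k_1$ is the spin Hall coefficient, so Theorem~\ref{t.flux} says that this coefficient is never fractional. Even at rational flux it adds to Theorem~\ref{t.main}. For example, exchanging the spins gives $e(\alpha,\mu)=e(1-\alpha,\mu)$. Hence $k_1=0$ if $\alpha_0=1/2$, and the $\pi$-flux model has no plateau with $0<\rho<2$, although $\rho=1$ means two particles per magnetic cell.
\end{remark}

\begin{remark}
The hypotheses cannot simply be dropped. Take $p=1$ and $K=0$. A plateau with $\rho=1$ appears if the on-site interaction is repulsive, if a large Zeeman term is added, or if a nearest neighbor repulsion is added to the on-site attraction.
\end{remark}

\begin{remark}
We use the zeros of the partition function in the pairing field $h$. A Lee--Yang theorem for interacting fermions, including the attractive Hubbard model, was proved by Rayudu, Misawa, Zhao, and Takahashi \cite{RMZT}. That the Lee--Yang property gives a gap proportional to the field was shown for spin systems in \cite{RT,BGLW}. We include proofs of the versions we need, Proposition~\ref{p.ly} and the case $a=0$ of Proposition~\ref{p.key}(a), and claim no novelty for them. Those gap bounds vanish at $h=0$, which is the case that concerns us.
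\end{remark}

Section~\ref{sec.prelim} develops the tools, all of which concern finite systems. Theorems~\ref{t.main} and \ref{t.flux} are deduced from them in Section~\ref{sec.proof}.

\section{Lee--Yang Measures, Locality, and the Spectral Gap}\label{sec.prelim}

In this section a \emph{system} is a Hamiltonian \eqref{e.ham} on an arbitrary finite set $\Lambda$, with $\mu$ absorbed into $v$. Pairs with $K_{xy}\ne0$ are called bonds, and distances are measured in the graph they form. We fix $\kappa\ge1$ with $\sum_y\|K_{xy}\|\le\kappa$ for all $x$. We write $H(h)=H-hB$ and $\HH=\{\re h>0\}$. The map $w(m)=(1-m)/(1+m)$ sends $\overline\HH$ into the closed unit disc. Note that conjugation by $e^{i\pi N/2}$ fixes $H$ and changes the sign of every $\phi_x$.

Call an operator \emph{admissible} if it is either $1+z\phi_x$ with $\re z\ge0$, or
$$
\exp\Big(-t\Big(H-\sum_xh_x\phi_x\Big)\Big),\qquad t\ge0 .
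$$
In the second case $H$ is any operator \eqref{e.ham} with hopping $K+iK'$, where $K$ and $K'$ satisfy \eqref{e.tr}, and we require $\re h_x\ge\sum_y\|K'_{xy}\|$ for all $x$.

\begin{prop}\label{p.ly}
Let $F$ be a product of admissible operators whose parameters $z$, $h_x$, and $K+iK'$ are holomorphic functions on a domain in $\C^k$. Then $\Tr F$ either vanishes identically or has no zeros. In the latter case, $\re\big(\Tr(\phi_xF)/\Tr F\big)\ge0$ for every $x$.
\end{prop}

\begin{proof}
We combine the semigroup argument of Wei \cite{W} with a contraction in the manner of Lieb and Sokal \cite{LS81}. Consider first quadratic operators
$$
Q=-c^*Tc+\sum_x(h_xb_x^*+h'_xb_x),\qquad T=K+iK'+v .
$$
Let $\tilde c_x=(c_{x\downarrow}^*,-c_{x\uparrow}^*)^T$. By \eqref{e.tr}, $\sigma_2T\sigma_2$ is the transpose of $T$. Hence $[c,Q]=-Tc+h\tilde c$ and $[\tilde c,Q]=h'c+T\tilde c$, so $Q$ is represented by the matrix
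$$
M=\begin{pmatrix}-T&h\\h'&T\end{pmatrix}.
$$
By the trace formula for quadratic fermion operators \cite{K14}, $(\Tr e^{Q_1}\cdots e^{Q_l})^2$ is a non-zero multiple of $\det(1+e^{M_1}\cdots e^{M_l})$. With $S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have
$$
SM+M^*S=2\begin{pmatrix}\re h'&iK'\\-iK'&\re h\end{pmatrix}.
$$
This is non-negative if $\re h_x,\re h_x'\ge\sum_y\|K'_{xy}\|$, and then $e^M$ does not decrease the form $\langle\xi,S\xi\rangle$. For $Q=\eta B$ with $\eta>0$ it increases the form strictly at every $\xi\ne0$. A product that contains such a factor cannot have the eigenvalue $-1$, so the corresponding trace is not zero.

Now apply the Trotter formula to $\Tr(e^{\eta B}F)$. The approximants contain exponentials of the above kind, factors $1+ub_x^*b_x$ with $u\ge0$, and factors $1+z\phi_x$. Replace each factor of the last two types by
$$
e^{yb_x^*}e^{y'b_x}=1+yb_x^*+y'b_x+yy'b_x^*b_x,
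$$
with its own variables $y,y'\in\overline\HH$. The resulting trace has no zeros. As a function of one pair of variables, write it as $a_0+a_1y+a_2y'+a_3yy'$. For $y=y'$ it equals $a_0(1+\xi y)(1+\xi'y)$, where $a_0\ne0$ and $\xi,\xi'\in\HH\cup\{0\}$. Therefore
$$
a_0+ua_3=a_0(1+u\xi\xi')\ne0,\qquad a_0+z(a_1+a_2)=a_0\big(1+z(\xi+\xi')\big)\ne0 .
$$
So the original factors can be restored one at a time without creating zeros. The first assertion follows from Hurwitz's theorem, in the Trotter limit and as $\eta\downarrow0$. Applied to $(1+z\phi_x)F$, it shows that $1+z\Tr(\phi_xF)/\Tr F\ne0$ for $z\in\HH$, which is the second assertion.
\end{proof}

Whenever we use Proposition~\ref{p.ly}, the trace is positive for suitable real parameters, so it does not vanish identically. In particular, by Vitali's theorem,
$$
m_x(h)=\lim_{\beta\to\infty}\frac{\Tr\phi_xe^{-\beta H(h)}}{\Tr e^{-\beta H(h)}}
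$$
exists locally uniformly on $\HH$ and has non-negative real part. For $h>0$ it lies in $[0,1]$. The Herglotz representation gives an even measure $\nu_x$ on $\R$ with
\begin{equation}\label{e.herglotz}
m_x(h)=\int\frac{h}{h^2+\lambda^2}\,d\nu_x(\lambda),\qquad\int\frac{d\nu_x(\lambda)}{1+\lambda^2}\le1 .
\end{equation}
We call $\nu_\Lambda=\sum_x\nu_x$ the \emph{Lee--Yang measure} of the system. For any measure we abbreviate $\nu[a]=\nu([-a,a])$. Recall that if functions from $\HH$ to $\overline\HH$ are holomorphic and converge on a real interval, then they converge on $\HH$ and their Herglotz measures converge vaguely.

The following statement is the basis of our argument. Its proof closes this section.

\begin{prop}\label{p.key}
Let $a\ge0$ and $\delta>0$.
\begin{itemize}
\item[(a)] If $\nu_\Lambda((-a,a))=0$, then the gap of $H(h)$ is at least $\sqrt{a^2+h^2}$ for all $h\in\R$.
\item[(b)] If $\nu_\Lambda[a+3\delta]<\delta/2\pi$, then $\nu_\Lambda[a]=0$.
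\end{itemize}
\end{prop}

The eigenvalues of $B$ are integers. The largest is the number $V$ of sites. It is simple, with eigenvector proportional to $\prod_x(1+b_x^*)|0\rangle$. The lowest eigenvalue $E_0(h)$ of $H(h)$ satisfies $E_0'=-\sum_xm_x$ for $h>0$, and first order perturbation theory gives $E_0(h)+Vh\to\sum_x(v_x-U_x/2)$ as $h\to\infty$. Consequently,
\begin{equation}\label{e.energy}
E_0(0)=\sum_x\varepsilon_x,\qquad\varepsilon_x=v_x-\frac{U_x}2-\int_0^\infty(1-m_x(h))\,dh .
\end{equation}

Say that sites $x,x'$ of two systems \emph{agree to distance $R$} if the balls of radius $R$ around them are isomorphic as rooted systems, up to a gauge transformation $c_y\mapsto e^{i\theta_y\sigma_3}c_y$. Such a transformation fixes every $\phi_y$. We write $O(R^{-\infty})$ for a quantity that is $O(R^{-k})$ for every $k$. The next proof follows the method of Penrose and Lebowitz \cite{PL} for deriving locality from the absence of zeros.

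\begin{prop}\label{p.local}
Suppose that $x$ and $x'$ agree to distance $R\ge2$. Then
\begin{equation}\label{e.local}
|w(m_x(h))-w(m_{x'}(h))|\le\begin{cases}2(\kappa/\re h)^R,&\re h\ge3\kappa,\\2e^{-R\re h/3\kappa},&0<\re h\le3\kappa.\end{cases}
\end{equation}
Moreover, with constants that depend only on $\kappa$ and, in {\rm(b)}, on $g$:
\begin{itemize}
\item[(a)] If $0\le a\le\frac12$ and $R^{-3/4}\le\delta\le\frac12$, then $\nu_x[a]\le\nu_{x'}[a+\delta]+O(R^{-\infty})$.
\item[(b)] If $\nu_x[g]=\nu_{x'}[g]=0$ with $g>0$, then $\varepsilon_x-\varepsilon_{x'}=O(R^{-\infty})$.
\end{itemize}
\end{prop}

\begin{proof}
Keep $\beta$ finite and multiply the hopping on each bond $f$ by a variable $s_f$. By Proposition~\ref{p.ly}, $w(m_x)$ becomes a holomorphic function, bounded by $1$, on the polydisc $|s_f|<\re h/\kappa$. To find the coefficient of a monomial, set the variables that do not occur in it to zero. The traces then factor over connected components, and only the component of $x$ survives in the quotient. Thus the coefficient vanishes unless all bonds of the monomial lie in this component, and it depends only on that subsystem. Now put all $s_f=s$. The difference $w(m_x)-w(m_{x'})$ vanishes to order greater than $R$ at $s=0$, and the Schwarz lemma gives the first bound in \eqref{e.local}. The three lines theorem gives the second. Both survive the limit $\beta\to\infty$.

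(a) By \eqref{e.herglotz}, $m_x$ extends to an odd function off the imaginary axis, with $|m_x(h)|\le C/|\re h|$ for $|h|\le2$. For such $h$, \eqref{e.local} yields
$$
|m_x(h)-m_{x'}(h)|\le C|\re h|^{-2}e^{-R|\re h|/3\kappa}.
$$
Choose a smooth $\chi$ between the indicator functions of $[-a,a]$ and $[-a-\delta,a+\delta]$, with $|\chi^{(j)}|\le C_j\delta^{-j}$. For each $k\ge2$ it has an almost analytic extension $\tilde\chi$, supported in $|h|\le2$, with $\tilde\chi(i\lambda)=\chi(\lambda)$ and $|\bar\partial\tilde\chi(h)|\le C_k\delta^{-k-1}|\re h|^k$. Since $\bar\partial m_x=\pi\nu_x$, with $\nu_x$ placed on the imaginary axis,
$$
\Big|\int\chi\,d(\nu_x-\nu_{x'})\Big|\le\frac1\pi\int_\C|\bar\partial\tilde\chi|\,|m_x-m_{x'}|\le C_k'\delta^{-k-1}R^{1-k}\le C_k'R^{(7-k)/4}.
$$

(b) By \eqref{e.local}, the integral of $|m_x-m_{x'}|$ over $[g/8,\infty)$ is exponentially small in $R$. By \eqref{e.herglotz}, $m_x-m_{x'}$ is holomorphic and bounded by a constant $C_g$ on $|h|\le g/2$. It is exponentially small on $[g/8,g/4]$, and hence also on $[0,g/8]$ by the two constants theorem. Now use \eqref{e.energy}.
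\end{proof}

We also need to recover $m_x$ from a field that acts only in a bounded region of space and time. For $x\in X\subseteq\Lambda$, let $H^X=H-h\sum_{y\in X}\phi_y$ and
\begin{equation}\label{e.mtilde}
\tilde m_{x,t,t'}(h)=\frac{\Tr\big(e^{-\beta H}e^{-tH^X}\phi_xe^{-t'H^X}\big)}{\Tr\big(e^{-\beta H}e^{-(t+t')H^X}\big)} .
\end{equation}
This function maps $\HH$ to $\overline\HH$.

\begin{prop}\label{p.box}
Fix $h\ge2\kappa$. Then $\tilde m_{x,t,t'}(h)-m_x(h)\to0$ as $t$, $t'$, and $\dist(x,\Lambda\setminus X)$ tend to infinity. The convergence is uniform in $\beta$ and over systems with a common bound on the number of bonds at a site.
\end{prop}

\begin{proof}
Fix $R$ and let $X$ contain the ball of radius $R+1$ around $x$. Multiply the bonds within this ball by variables $s_f$. Do this in $H^X$ and in the definition of $m_x$, but not in $e^{-\beta H}$. By Proposition~\ref{p.ly} and Vitali's theorem, $D(s)=w(\tilde m_{x,t,t'}(h))-w(m_x(h))$ is holomorphic and bounded by $2$ for $|s_f|<2$. With $T=\min(t,t')$, we claim that
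\begin{equation}\label{e.mixing}
|D(s)|\le2e^{-hT}\quad\text{if $s$ is real and has at most $R$ non-zero entries.}
\end{equation}

For such $s$, the connected component $Y$ of $x$ lies in the ball of radius $R$. Hence $H^X=H_Y(h)+H'$, where $H_Y$ is the system on $Y$, and $H'$ is self-adjoint, even, and supported outside $Y$. The operator $W=e^{-(t+t')H'/2}e^{-\beta H}e^{-(t+t')H'/2}$ is positive definite, and $\tilde m_{x,t,t'}(h)$ is the value at $\zeta=h$ of
$$
F(\zeta)=\frac{\Tr\big(We^{-tH_Y(\zeta)}\phi_xe^{-t'H_Y(\zeta)}\big)}{\Tr\big(We^{-(t+t')H_Y(\zeta)}\big)} .
$$
By Proposition~\ref{p.ly}, $F$ maps $\HH$ to $\overline\HH$. For large real $\zeta$, the gap of $H_Y(\zeta)$ on the Fock space of $Y$ is at least $\zeta-2\|H_Y\|$, and its ground state expectation of $\phi_x$ is $m_x(\zeta)$. So $F(\zeta)-m_x(\zeta)=O(e^{-T\zeta})$ as $\zeta\to+\infty$. The function $e^{T\zeta}(w(F(\zeta))-w(m_x(\zeta)))$ is thus of exponential type in $\HH$, is bounded on the positive axis, and has boundary values of modulus at most $2$. The Phragm\'en--Lindel\"of principle, applied in the two quadrants and then in $\HH$, bounds it by $2$. This proves \eqref{e.mixing}.

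The number of variables is bounded in terms of $R$. By \eqref{e.mixing}, any locally uniform limit of the functions $D$ as $T\to\infty$ vanishes on all coordinate subspaces of dimension at most $R$, and hence to order greater than $R$ at $0$. Montel's theorem and the Schwarz lemma give $\limsup|D(1,\dots,1)|\le2^{1-R}$. Since $R$ is arbitrary and $m_x(h)\in[0,1]$, the proposition follows.
\end{proof}

The next statement is needed only for Theorem~\ref{t.flux}.

\begin{prop}\label{p.lip}
Let $\Lambda,\Lambda'$ be systems with the same sites and the same $v,U$, whose hoppings satisfy $\sum_y\|K_{xy}-K'_{xy}\|\le\epsilon$ for all $x$. Then $\nu_\Lambda[a]\le\nu_{\Lambda'}[a+2\epsilon]$ for all $a\ge0$.
\end{prop}

\begin{proof}
Let $Z(h,s)=\Tr e^{-\beta H(h)}$ for the hopping $K+s(K'-K)$. This entire function is even in $h$ and has no zeros with $|\re h|>\epsilon|\im s|$. By Weierstrass preparation, its zeros $h=i\lambda(s)$ locally form finitely many continuous branches, which are holomorphic off a discrete set. They satisfy $|\im\lambda(s)|\le\epsilon|\im s|$. Hence, for real $s$, they are real and move with speed at most $\epsilon$.

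For real $s$, Hadamard's theorem gives $Z(h,s)=Z(0,s)\prod_j(1+h^2/\lambda_j^2)$. Taking logarithmic derivatives, we see that $\beta^{-1}\sum_j(\delta_{\lambda_j}+\delta_{-\lambda_j})$ converges vaguely to the Lee--Yang measure as $\beta\to\infty$. Compare $s=0$ with $s=1$.
\end{proof}

The following algebraic fact will bound all cumulants by two-point functions.

\begin{prop}\label{p.cumulant}
Let $P(z_1,\dots,z_q)$ be a polynomial of degree at most one in each variable, with coefficients of modulus at most one. Assume that $P(0)=1$, that $P(-z)=P(z)$, and that $P$ has no zeros in $\HH^q$. Then, for every partition of $\{1,\dots,q\}$ into non-empty sets $S,S'$,
$$
|\partial_1\cdots\partial_q\log P(0)|\le C_q\,\Sigma,\qquad\text{where }\ \Sigma=\sum_{j\in S,\,k\in S'}|\partial_j\partial_kP(0)| .
$$
\end{prop}

\begin{proof}
Let $\eta=1/4q$. On the polydisc $\Delta=\{\max_j|z_j|\le2\eta\}$ we have $|P-1|\le e^{1/2}-1<2/3$. Put $F_j=\partial_jP/P$ and $W_{jk}=\partial_kF_j=W_{kj}$. Since $P$ is affine in $z_j$, we have $\re F_j\ge0$ on $\HH^q$. Since $P$ is even, $\re F_j\le0$ on $(-\HH)^q$.

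Let $z\in\Delta$ be purely imaginary and let $\theta\in[0,\infty)^q$. By continuity, the rational function $f(t)=F_j(z+t\theta)$ satisfies $\re t\cdot\re f(t)\ge0$. It therefore has the form
$$
f(t)=ic+c_0t+\sum_l\frac{c_l}{t-i\lambda_l},\qquad c,\lambda_l\in\R,\quad c_0,c_l\ge0 .
$$
Thus $f'(iy)=c_0+\sum_lc_l(y-\lambda_l)^{-2}$. This shows that $W_{jk}(z)\ge0$. It also shows that $f'(i)\le4f'(0)$ if $z+t\theta\in\Delta$ for all $|t|\le2$, because then $|\lambda_l|\ge2$.

Take $\theta\in[\eta/2,\eta]^q$, split it as $\theta_S+\theta_{S'}$, and let $\Psi=\sum_{j\in S,k\in S'}\theta_j\theta_kW_{jk}$. The last inequality for $F_j$, $j\in S$, along the line $t\theta_{S'}$ gives $\Psi(i\theta_{S'})\le4\Psi(0)$. For $F_k$, $k\in S'$, along the line $i\theta_{S'}+t\theta_S$ it gives $\Psi(i\theta)\le4\Psi(i\theta_{S'})$. As $W_{jk}(0)=\partial_j\partial_kP(0)$, we obtain
$$
0\le W_{jk}(i\theta)\le64\,\Sigma,\qquad j\in S,\ k\in S'.
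$$
Now $P^2W_{jk}$ is a polynomial of degree at most $2q$ that is bounded by $C\Sigma$ on a fixed cube. So its coefficients are bounded by $C_q\Sigma$, and $|W_{jk}|\le C_q'\Sigma$ on $\Delta$. Cauchy's estimate in the remaining $q-2$ variables finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
For $h\in\C$, list the eigenvalues $E_0,E_1,\dots$ of $H(h)$, with algebraic multiplicity, by increasing real part. Put
$$
u=-\re E_0,\qquad u_2=-\re(E_0+E_1),\qquad\gamma=2u-u_2=\re(E_1-E_0)\ge0 .
$$
These functions are continuous and even. Since $u$ and $u_2$ are the logarithms of the spectral radii of $e^{-H(h)}$ and of its second exterior power, they are subharmonic by Vesentini's theorem \cite[Section~6.4]{R}. Moreover,
$$
u(h)=\limsup_{\beta\to\infty}\beta^{-1}\log|\Tr e^{-\beta H(h)}|,
$$
because the dominant eigenvalues contribute a non-zero trigonometric polynomial in $\beta$. Integrating \eqref{e.herglotz}, we find
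$$
u(h)=u(1)+\frac12\int\log\Big|\frac{h^2+\lambda^2}{1+\lambda^2}\Big|\,d\nu_\Lambda(\lambda)
$$
off the imaginary axis. Hence $\frac1{2\pi}\Delta u$ is the measure $\nu_\Lambda$, placed on that axis.

(a) The eigenvalues of $H(h)$ lie within $\|H\|$ of those of the normal matrix $-hB$. If $\re h>2\|H\|$, exactly one of them lies that close to $-hV$. So $\gamma(h)\ge|\re h|-2\|H\|$ for all $h$. On $\Omega=\C\setminus\{i\lambda:|\lambda|\ge a\}$ the function $u$ is harmonic. Therefore $\gamma(h)-\re\sqrt{h^2+a^2}$, with the principal root, is superharmonic on $\Omega$. It is bounded below and is non-negative on $\partial\Omega$. By the extended minimum principle \cite[Section~3.6]{R}, it is non-negative on $\Omega$. This proves (a). The case $a=0$ gives $\gamma(h)\ge|\re h|$ for every system and every $h\in\C$.

(b) The mean of $\gamma$ over the circle of radius $\delta$ around $i\lambda$ is thus at least $2\delta/\pi$. Jensen's formula for $u$ and the submean inequality for $u_2$ give
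$$
\gamma(i\lambda)\ge\frac{2\delta}\pi-2\int\log^+\frac\delta{|\lambda-\lambda'|}\,d\nu_\Lambda(\lambda').
$$
Since $\int_\R\log^+(\delta/|t|)\,dt=2\delta$,
$$
\int_{a+\delta}^{a+2\delta}\gamma(i\lambda)\,d\lambda\ge\frac{2\delta^2}\pi-4\delta\,\nu_\Lambda[a+3\delta]>0 .
$$
So $\gamma(\pm i\lambda)>0$ for some $\lambda>a$, and then $\gamma>0$ on the whole circle $|h|=\lambda$. Near this circle $E_0$ is a simple eigenvalue and a single-valued holomorphic function. The flux of $\nabla u$ through the circle is the increment of $-\im E_0$ along it, which is zero. This flux equals $2\pi\nu_\Lambda[\lambda]$.
\end{proof}

\section{Proof of the Main Results}\label{sec.proof}

We treat the two theorems together. In the magnetic case, $\CT_L=\CT_L(\alpha)$ consists of the tori with periods in $[L,2L]$ and hopping \eqref{e.hof}, where now $A_{xy}\in\R/\Z$ and the flux through each plaquette is within $100L^{-2}$ of $\alpha$. Fluxes are represented by real numbers near $\alpha$. Any assignment of fluxes with integer sum is realized by some $A$, so $\CT_L(\alpha)$ is not empty. In the periodic case, all references to $\alpha$ should be ignored.

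On a cube of radius $\ell\le L/4$ around any cell of $\Lambda\in\CT_L$, there is a gauge in which
\begin{equation}\label{e.gauge}
\text{the hopping differs by $O(\ell L^{-2})$ from that of $\Gamma$ around $0$.}
\end{equation}
In the periodic case there is no difference at all. It follows that $E_\Lambda/|\Lambda|\to e$ in both cases. In the definition of a pair correlation function we may center each torus at any of its cells.

For $h>0$, \eqref{e.local} shows that $m_x(h)$ is approximated, uniformly over all systems, by the same function for a large cube around $x$. The latter depends continuously on the couplings, since its ground state is simple by Proposition~\ref{p.key}(a). Hence, by \eqref{e.gauge}, the sum of $m_x(h)$ over a cell of $\Lambda$ converges as $L\to\infty$, uniformly in the cell, to a limit $m(h)$ that is continuous in $(\alpha,\mu)$. Let $\nu$ be the Herglotz measure of $m$. Then $\nu_\Lambda/|\Lambda|\to\nu$ vaguely, and $\nu$ is vaguely continuous in $(\alpha,\mu)$.

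Here is the idea of the proof. A plateau gives no direct information about the gap on a torus, as it tolerates $o(|\Lambda|)$ low-lying charged excitations. It does give a charge gap in a local limit, and hence decay of pair correlations there. By Proposition~\ref{p.cumulant} all cumulants then decay, so $\nu$ has very little mass near $0$. By locality the same is true of $\nu_\Lambda$, and Proposition~\ref{p.key} turns little mass into none. This yields a gap on all large tori, whatever their periods. The particle number is then an even integer that is also a sum of local terms, and the filling rules follow by comparing different tori.

The first lemma adapts arguments of Bratteli, Kishimoto, and Robinson \cite{BKR} and of Hastings and Koma \cite{HK}. We use the Lieb--Robinson bound for lattice fermions \cite{NSY}: for even observables $O,O'$ with supports of bounded size, $\|[O(t),O']\|\le C\|O\|\|O'\|e^{C|t|-\dist(O,O')}$, uniformly in the volume.

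\begin{lemma}\label{l.decay}
If $\mu$ belongs to a plateau, or if condition {\rm(c)} of Theorem~\ref{t.main} holds, then some pair correlation function at $\mu$ satisfies \eqref{e.moment}.
\end{lemma}

\begin{proof}
Write $H_\mu=H-\mu N$. We first find $g>0$ and a local limit $\omega$ of the states $\omega_\Lambda$ such that
\begin{equation}\label{e.chargegap}
\omega(O^*[H_\mu,O])\ge g\,\omega(O^*O)\quad\text{for all local $O$ with }[N,O]=\pm2O .
\end{equation}
Under (c) this holds on each large torus, since $O$ maps the ground state to its orthogonal complement. It then holds for any limit.

Suppose instead that $[\mu-g/2,\mu+g/2]$ lies in a plateau, and let $\mu'=\mu\pm g/2$. The affine function $s\mapsto\omega_\Lambda(H_s)$ is tangent to the concave function $E_\Lambda$ at $\mu$. Since $e$ is affine on the plateau,
\begin{equation}\label{e.almost}
\omega_\Lambda(H_{\mu'})=E_\Lambda(\mu')+o(|\Lambda|).
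\end{equation}
Fix an even local $O$, and let $O_i$ be its copy at the cell $i$ of $\Lambda$, in the gauge \eqref{e.gauge} centered at $i$. For small $t>0$, the quantum channel with Kraus operators $\sqrt t\,O_i$ and $(1-tO_i^*O_i)^{1/2}$ changes $\omega_\Lambda(H_{\mu'})$ by $t\,\omega_\Lambda(O_i^*[H_{\mu'},O_i])$, up to an error of order $t^2$ that is uniform in $\Lambda$ and $i$. For well separated cells these changes add up. In view of \eqref{e.almost}, for each $\eta>0$ the proportion of cells with $\omega_\Lambda(O_i^*[H_{\mu'},O_i])<-\eta$ must therefore tend to zero. By a diagonal argument over a countable dense set of observables, we can center the tori so that a limit state satisfies $\omega(O^*[H_{\mu'},O])\ge0$ for all even local $O$ and both values of $\mu'$. This implies \eqref{e.chargegap}.

The state $\omega$ is invariant under the dynamics of $H_\mu$ on $\Gamma$. Let $\Omega$ be its GNS vector and $\mathsf H$ the generator, with $\mathsf H\Omega=0$. By the Lieb--Robinson bound, \eqref{e.chargegap} extends to $O=\int f(t)b_x(t)\,dt$ with $f$ a Schwartz function, and likewise with $b_x^*$. Hence $\phi_x\Omega$ lies in the spectral subspace of $\mathsf H$ for $[g,\infty)$. The real-time correlations on the tori converge to those of $\omega$. So the associated spectral measures, which are carried by $[0,\infty)$, converge weakly, and
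$$
G_\Lambda(x,y,\tau)\to G(x,y,\tau)=\langle\phi_x\Omega,e^{-\tau\mathsf H}\phi_y\Omega\rangle .
$$

Take a smooth $\chi$ that is $0$ below $g/2$ and $1$ above $g$, and write $\chi(E)E^{-2}e^{-\tau E}=\int f_\tau(t)e^{itE}dt$. Then $|f_\tau(t)|\le C_ke^{-g\tau/4}(1+|t|)^{-k}$ for every $k$. With the local observable $\psi_y=[H_\mu,[H_\mu,\phi_y]]$ we have
$$
G(x,y,\tau)=\int f_\tau(t)\,\omega\big([\phi_x,\psi_y(t)]\big)\,dt,
$$
because the second term of the commutator contains $\chi(-\mathsf H)\phi_x\Omega=0$. The Lieb--Robinson bound now gives $|G(x,y,\tau)|\le C_k'e^{-g\tau/4}(1+|x-y|)^{-k}$ for every $k$.
\end{proof}

\begin{lemma}\label{l.thin}
If a pair correlation function satisfies \eqref{e.moment}, then $\nu[a]\le Ca^{4d+2}$ for all $a>0$.
\end{lemma}

\begin{proof}
Let $q=4d+2$ and absorb $\mu$ into $H$. Let $R$ be a multiple of $4$, let $X$ be a cube of $R^d$ cells, and let $\Lambda$ be a large torus from the sequence that defines $G$. The function
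$$
Z(h)=\omega_\Lambda\big(e^{-R(H^X-E_\Lambda)}\big)
$$
is even, entire, and of exponential type, and $Z(0)=1$. Since $\omega_\Lambda$ is a limit of Gibbs states, Proposition~\ref{p.ly} and Hurwitz's theorem show that its zeros are imaginary. Thus $Z(h)=\prod_j(1+h^2/\lambda_j^2)$. The Herglotz measure of $Z'/Z$ is $\tilde\nu=\sum_j(\delta_{\lambda_j}+\delta_{-\lambda_j})$, and
\begin{equation}\label{e.sumrule}
(q-1)!\int\lambda^{-q}\,d\tilde\nu(\lambda)=|(\log Z)^{(q)}(0)| .
\end{equation}

Given points $Y_j=(x_j,\tau_j)\in X\times[0,R]$, labelled so that $\tau_1\le\dots\le\tau_q$, put
$$
P(z)=\omega_\Lambda\big((1+z_1\phi_{x_1})\,e^{-(\tau_2-\tau_1)(H-E_\Lambda)}\,(1+z_2\phi_{x_2})\cdots(1+z_q\phi_{x_q})\big).
$$
By the Dyson expansion, $(\log Z)^{(q)}(0)$ is the integral of $\partial_1\cdots\partial_q\log P(0)$ over $(X\times[0,R])^q$. The polynomial $P$ satisfies the hypotheses of Proposition~\ref{p.cumulant}, again by Proposition~\ref{p.ly}. For $j<k$ we have $\partial_j\partial_kP(0)=G_\Lambda(x_j,x_k,\tau_k-\tau_j)$.

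Let $D_{jk}=|x_j-x_k|+|\tau_j-\tau_k|$ and $D=\max D_{jk}$. The points can be split into two non-empty groups at mutual distance at least $D/q$. Hence
$$
|\partial_1\cdots\partial_q\log P(0)|\le C\sum_{j<k}|G_\Lambda(x_j,x_k,\tau_k-\tau_j)|\,\mathbf 1_{\{D\le qD_{jk}\}} .
$$
Integrating over the $q-2$ points other than $Y_j,Y_k$ produces at most a factor $C(1+D_{jk})^{(d+1)(q-2)}$, and $(d+1)(q-2)=4d(d+1)$. For each $R$, choose $\Lambda$ far enough along the sequence. Then \eqref{e.moment}, \eqref{e.sumrule}, and dominated convergence give
\begin{equation}\label{e.thin}
\tilde\nu[a]\le CR^{d+1}a^q\quad\text{for all }a>0,
\end{equation}
with $C$ independent of $R$.

On the other hand, $Z'/Z=\sum_{x\in X}\int_0^R\tilde m_{x,t,R-t}\,dt$, with the functions \eqref{e.mtilde} taken in the limit $\beta\to\infty$. Keep only those $(x,t)$ that lie in the middle half of $X\times[0,R]$ in each direction. Every discarded term maps $\HH$ to $\overline\HH$, so the Herglotz measure of what remains is at most $\tilde\nu$. By Proposition~\ref{p.box}, what remains, divided by $(R/2)^{d+1}$, converges to $m(h)$ for every $h\ge2\kappa$ as $R\to\infty$. The lemma follows from \eqref{e.thin} by vague convergence.
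\end{proof}

\begin{lemma}\label{l.criterion}
There is $L_*$, depending only on $d,p,r,\kappa$, with the following property. If $M\ge L_*$ is an integer, $g=M^{-1/2}$, and
\begin{equation}\label{e.criterion}
\nu[20g]<M^{-2d-3/4},
\end{equation}
then $\nu_\Lambda[g]=0$ for all $L\ge25M$ and all $\Lambda\in\CT_L$.
\end{lemma}

\begin{proof}
Let $L$ be large and $\delta=L^{-1/2}$. Let $\Lambda\in\CT_L$, and let $\Lambda'\in\CT_{L'}$ with $L'\ge L/2$. Fix $x\in\Lambda$. The torus $\Lambda'$ contains at least $cL^{-d}|\Lambda'|$ disjoint cubes of radius $\lfloor L/10\rfloor$. By \eqref{e.gauge}, we can change its hopping by $O(1/L)$ so that each of these cubes becomes gauge equivalent to the cube around $x$. (No change is needed in the periodic case.) Call the new system $\Lambda''$. Each cube contains a site that agrees with $x$ to a distance proportional to $L$. For $a\le1/2$, Propositions~\ref{p.local}(a) and \ref{p.lip} give
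$$
cL^{-d}|\Lambda'|\big(\nu_x[a]-O(L^{-\infty})\big)\le\nu_{\Lambda''}[a+\delta]\le\nu_{\Lambda'}[a+2\delta].
$$
Summing over $x$, we get
$$
\nu_\Lambda[a]\le CL^{2d}\,\frac{\nu_{\Lambda'}[a+2\delta]}{|\Lambda'|}+O(L^{-\infty}).
$$
Since $L^{-3/4}=o(\delta)$, Proposition~\ref{p.key}(b) shows that, for $L\ge L_*$ and $0\le a\le1/4$,
\begin{equation}\label{e.step}
\nu_{\Lambda'}[a+5L^{-1/2}]\le L^{-2d-3/4}|\Lambda'|\quad\Longrightarrow\quad\nu_\Lambda[a]=0 .
\end{equation}

We may assume $20g\le1/4$. By \eqref{e.criterion} and vague convergence, the hypothesis of \eqref{e.step} holds with $L=M$, $a=15g$, and a very large $\Lambda'$. Now apply \eqref{e.step} successively with $L=2^jM$ and $L'=L/2$, for $j=1,2,\dots$. The total loss in $a$ is $5g\sum_{j\ge1}2^{-j/2}<13g$. So $\nu_{\Lambda'}[2g]=0$ for all $j\ge0$ and all $\Lambda'\in\CT_{2^jM}$. If $L\ge25M$, then $5L^{-1/2}\le g$, and one more application of \eqref{e.step}, with $a=g$, completes the proof.
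\end{proof}

\begin{lemma}\label{l.number}
Suppose that a pair correlation function at $(\alpha_0,\mu_0)$ satisfies \eqref{e.moment}. Then there are $g>0$, an integer $M$, and open intervals $J\ni\alpha_0$, $I\ni\mu_0$ such that the following holds for $\alpha\in J$, $L\ge25M$, and $\Lambda\in\CT_L(\alpha)$.
\begin{itemize}
\item[(a)] $\nu_\Lambda[g]=0$ for every $\mu\in I$.
\item[(b)] The ground state is simple, and its particle number $N_\Lambda$ is even and independent of $\mu\in I$. The interval $I$ is a plateau.
\item[(c)] If $\rho$ is the density of this plateau, then $N_\Lambda=\rho|\Lambda|+O(L^{-\infty})$, uniformly in $\alpha$. In the magnetic case we assume here that all plaquettes of $\Lambda$ have flux exactly $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{l.thin}, $\nu[20M^{-1/2}]\le CM^{-2d-1}$, so \eqref{e.criterion} holds at $(\alpha_0,\mu_0)$ for some $M\ge L_*$. The mass of a compact interval is upper semicontinuous under vague convergence. Hence \eqref{e.criterion} holds on a neighborhood $J\times I$, and Lemma~\ref{l.criterion} gives (a).

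By Proposition~\ref{p.key}(a), the ground state of $H_\Lambda-\mu N-hB$ is simple for all $\mu\in I$ and $h\ge0$. At $h=0$, its particle number is therefore constant on $I$. So $E_\Lambda$ is affine on $I$, and so is $e$. The parity $(-1)^N$ is conserved for all $h$, and it equals $1$ in the limit $h\to\infty$. This proves (b).

For (c), let $\Lambda'\in\CT_{jL}(\alpha)$ be the cover of $\Lambda$ whose periods are $j$ times as large. Each site of $\Lambda'$ agrees with its image to a distance proportional to $L$. By \eqref{e.energy} and Proposition~\ref{p.local}(b), $E_\Lambda/|\Lambda|-E_{\Lambda'}/|\Lambda'|=O(L^{-\infty})$, uniformly in $j$. Thus $E_\Lambda(\mu)=|\Lambda|e(\mu)+O(L^{-\infty})$ for $\mu\in I$. Subtract these relations at two points of $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Lemma~\ref{l.decay}, each of (a) and (c) implies (b). Assume (b). Lemma~\ref{l.number}(b) gives (a). Lemma~\ref{l.number}(a) and Proposition~\ref{p.key}(a) give (c), together with the bound $\sqrt{g^2+h^2}$.

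By Lemma~\ref{l.number}, $\rho L_1\cdots L_d$ is within $O(L^{-\infty})$ of an even integer for all $L_1,\dots,L_d\in\{L,L+1\}$. Now
\begin{equation}\label{e.alternating}
\sum_{j\in\{0,1\}^d}(-1)^{d-j_1-\dots-j_d}\prod_{i=1}^d(L+j_i)=1 .
\end{equation}
Hence $\rho$ is within $O(L^{-\infty})$ of $2\Z$ for every large $L$, so $\rho\in2\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.flux}]
Lemmas~\ref{l.decay} and \ref{l.number} provide $I$ and $J$ such that $I$ is a plateau for each $\alpha\in J$. Its density $\rho(\alpha)$ is continuous because $e$ is.

Fix periods in $[L,2L]$ with $L$ large. For an integer $\Phi$ with $\Phi/|\Lambda|\in J$, let $\mathcal A_\Phi$ be the set of gauge fields with total flux $\Phi$ that define an element of $\CT_L(\Phi/|\Lambda|)$. This set is connected. Indeed, the allowed flux assignments form a convex set, the difference of two of them is the curl of a real function on the bonds, and the gauge fields with given fluxes form a torus. The ground state is simple throughout $\mathcal A_\Phi$, so its particle number is a constant $N(\Phi)\in2\Z$.

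Suppose that also $(\Phi+2)/|\Lambda|\in J$. Choose two squares of side $\lceil L/5\rceil$ at distance at least $L/5$ from each other. Starting from a uniform field in $\mathcal A_\Phi$, spread one additional unit of flux evenly over the first square, over the second, or over each of them. The new fields lie in $\mathcal A_{\Phi+1}$, $\mathcal A_{\Phi+1}$, and $\mathcal A_{\Phi+2}$. Every site is at distance at least $L/10$ from one of the squares. Adding flux to that square changes a neighborhood of the site, of radius proportional to $L$, only by a gauge transformation. By \eqref{e.energy} and Proposition~\ref{p.local}(b), the alternating sum of the four ground state energies is $O(L^{-\infty})$ for each $\mu\in I$. Subtracting at two points of $I$, we obtain
$$
N(\Phi+2)-2N(\Phi+1)+N(\Phi)=O(L^{-\infty}).
$$
The left side is an integer, so it vanishes for large $L$. Therefore $N(\Phi)=2(a_\Lambda+a'_\Lambda\Phi)$ with integers $a_\Lambda,a'_\Lambda$ that depend only on the periods. By Lemma~\ref{l.number}(c),
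\begin{equation}\label{e.grid}
|\Lambda|\,\rho(\Phi/|\Lambda|)=2(a_\Lambda+a'_\Lambda\Phi)+O(L^{-\infty})\quad\text{whenever }\Phi/|\Lambda|\in J .
\end{equation}

Thus the continuous function $\rho$ is approximated uniformly, on finer and finer grids, by affine functions whose slopes are even integers. It follows that $\rho(\alpha)=2(k_0+k_1\alpha)$ on $J$ with $k_0\in\R$ and $k_1\in\Z$, and that $a'_\Lambda=k_1$ for large $L$. Then \eqref{e.grid} reads $k_0|\Lambda|=a_\Lambda+O(L^{-\infty})$, and \eqref{e.alternating} shows that $k_0\in\Z$.
\end{proof}

\end{document}
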